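\documentclass[11pt,reqno]{amsart}

\usepackage[hscale=0.70,vscale=0.775,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\O{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\Om{\Omega}
\def\la{\lambda}
\def\La{\Lambda}
\def\ep{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
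\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Fano complete intersections with ordinary double points]
{K-stability of Fano complete intersections with ordinary double points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fano complete intersection of dimension at least three with at most
ordinary double points is K-stable, and so carries a weak K\"ahler--Einstein metric,
whenever its index is smaller than a weighted mean of its degrees.
The codimension is arbitrary and no generality is assumed.
The result applies in particular to all such varieties of index one.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the K-stability of Fano complete intersections in projective
space. It is expected that all smooth ones, apart from linear spaces and quadrics, are K-stable,
and one would like to know which singularities can be allowed.

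Our point of departure is the following theorem of de Fernex \cite{dF21}.

\begin{theorem}
\label{t:dF}
A hypersurface of degree $n+1$ in $\P^{n+1}$ whose singularities are isolated ordinary
double points is K-stable if $n \ge 5$.
\end{theorem}

The smooth case is due to Fujita \cite{Fuj19}.
Theorem~\ref{t:dF} is deduced from birational superrigidity through the criterion of
Stibitz and Zhuang \cite{SZ19}. Arguments of this kind also apply to complete intersections
of index one when the dimension $n$ is large compared to the codimension $c$.
Zhuang treated the smooth ones with $n \ge 10c$ \cite{Zhu20}, and Liu and Zhuang
allowed singularities \cite{LZ21}. Superrigidity is no longer available in higher index.

For smooth varieties there are other methods. Abban and Zhuang proved K-stability
for hypersurfaces of index two, for hypersurfaces of index $r$ and dimension $n \ge r^3$,
and for most prime Fano threefolds \cite{AZ22,AZ23}.
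Among recent preprints, K.~Liu and H.~Xu treat all smooth Fano quartics and all smooth Fano hypersurfaces
of degree $d \ge 3$ and dimension $n \le 2d$ \cite{LX26};
Hu treats the smooth complete intersections of type $(2,n)$ in $\P^{n+2}$ \cite{Hu26};
and Campo, DeVleming and Duarte Guerreiro treat the general complete intersection of
each multidegree \cite{CDD26}. These results do not cover all complete intersections
of index one, even in the smooth case. We refer to \cite{XZ26} for a discussion of the open problems.

We remove from Theorem~\ref{t:dF} the restriction on the codimension,
and lower the dimension as far as possible.

\begin{theorem}
\label{t:index-one}
Every Fano complete intersection of index one and dimension $n \ge 3$
with at most isolated ordinary double points is K-stable.
\end{theorem}

This is a special case of a result which allows the index to grow.
Let $X \subset \P^{n+c}$ be a complete intersection of hypersurfaces of degrees
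$d_1,\dots,d_c \ge 2$, with $c \ge 1$. Its index is $r = n+1-\sum (d_i-1)$. We set
\[
\bar d := \frac{\sum (d_i-1)}{\sum (1-1/d_i)},
\]
which is the mean of the degrees $d_i$ taken with weights $1-1/d_i$.

\begin{theorem}
\label{t:main}
Let $X$ be a Fano complete intersection of dimension $n \ge 3$ and index $r < \bar d$,
with at most isolated ordinary double points. Then $X$ is K-stable, and it
admits a weak K\"ahler--Einstein metric.
\end{theorem}

Since $\bar d \ge 2$, this contains Theorem~\ref{t:index-one}. It also covers index two,
unless all the equations are quadrics, and it covers all nodal Fano hypersurfaces of degree
$d \ge (n+3)/2$. We do not assume that $X$ is $\Q$-factorial.
The statement becomes false if one allows either $n=2$ or $r = \bar d$
(see Example~\ref{eg:sharp}).
The proof does not reach the range $r \ge \bar d$, and we do not settle the K-stability of
smooth Fano complete intersections of arbitrary index.

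Here is the idea. If $X$ is not K-stable, then the cone over $X$ has an optimal degeneration,
by \cite{LXZ22}. We extend this degeneration to the ambient affine space, giving the equations
of $X$ weights that are as small as possible.
The constant vector fields on the affine space then degenerate to derivations of degree $-1$,
and translating valuations along these derivations produces new test valuations.
We find that either the optimal degeneration can be improved, which is absurd, or it can be moved
in a definite direction without losing optimality. Ekeland's variational principle provides an optimal
degeneration which cannot be moved in this way.

Several ingredients are borrowed. Proposition~\ref{p:adjunction} is a form of the adjunction
for stability thresholds of \cite{AZ22}, and Lemma~\ref{l:compose} is the usual composition
of degenerations, as in \cite{LWX21}. Differentiating sections to control their vanishing is a classical
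device (see, e.g., \cite{EKL95}). As in \cite{dF21}, the property of an ordinary double point that we use
is that its Jacobian ideal is the maximal ideal.

\section{Preliminaries on valuations}

The ground field is $\C$.

\subsection{Log discrepancies}

By a \emph{cone} we mean a variety $Y = \Spec B$ with log terminal singularities, where
$B = \bigoplus_{l \ge 0} B_l$ is a graded domain with $B_0 = \C$ and $B_1 \ne 0$,
whose canonical sheaf is generated by a homogeneous form $\Om$.
Let $N = \dim Y$, and let $K$ be the function field of $Y$.

Valuations are real valued and trivial on $\C$. A \emph{valuation on $B$} is a valuation $u$ of $K$ such that
$u(\sum g_l) = \min u(g_l)$ for $g_l \in B_l$. It may take negative values on $B$, and we write
$u \ge 0$ if it does not. We denote by $\deg$ the valuation taking the value $l$ on $B_l \setminus \{0\}$.

A valuation $u$ is \emph{quasi-monomial} if there are $g_1,\dots,g_N \in K$ whose initial forms in
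$\gr_u K$ are algebraically independent. We call such elements \emph{coordinates} for $u$.
By Abhyankar's inequality, the class of quasi-monomial valuations is stable under restriction to subfields.
The \emph{log discrepancy} of a quasi-monomial valuation is
\begin{equation}
\label{eq:A}
A(u) = u(h), \qquad\text{where}\quad \Om = h\,\frac{dg_1}{g_1} \wedge\dots\wedge \frac{dg_N}{g_N}
\end{equation}
and the $g_i$ are coordinates for $u$. Replacing $h$ and the $g_i$ by their initial forms gives
the \emph{initial form} of $\Om$. The \emph{order} of a derivation $\eta$ of $K$ is
\begin{equation}
\label{eq:order}
u(\eta) := \inf_{g \in K^\times} \big(u(\eta g) - u(g)\big) = \min_i u(\eta g_i/g_i).
\end{equation}

To check these formulas, take local coordinates $z_i$ on a smooth model where $u$ is monomial,
with its nonzero weights rationally independent.
The derivations $z_i\,\partial/\partial z_i$ do not decrease $u$, and the logarithmic Jacobian of the $g_i$
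with respect to the $z_i$ has value zero exactly when the $g_i$ are coordinates.
This also shows that $A(u) \ge u(h)$ in \eqref{eq:A} for arbitrary algebraically independent $g_i$,
and that $A(u)$ is the usual log discrepancy when $u \ge 0$.
The latter is defined and lower semicontinuous on the space of all valuations $u \ge 0$
(see \cite{JM12,BJ20}).

\subsection{Expected vanishing}

Let $u$ be a valuation on $B$ of finite log discrepancy.
Let $W_l(u)$ be the sum of the values of $u$ on a basis of $B_l$ compatible with the filtration
induced by $u$. We set
\[
b(u) := N \lim_{l \to \infty} \frac{W_l(u)}{l \dim B_l}.
\]
This is $N$ times the expected order of vanishing of \cite{BJ20}. It is monotone in $u$, and $b(\deg) = N$.

\begin{example}
\label{eg:product}
Extend $u$ monomially to $B[t]$, where $t$ has degree $d$ and value $\sigma$.
The extension has invariants $A(u) + \sigma$ and $b(u) + \sigma/d$. The second formula follows from
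\[
b(u) = \lim_{q \to 1^-} (1-q)\, \frac{\sum W_l(u)\, q^l}{\sum (\dim B_l)\, q^l},
\]
since the right-hand side is additive in tensor products.
\end{example}

\begin{example}
\label{eg:twist}
Suppose that $B$ has a second grading, by real \emph{weights}, and let $\wt$ be the corresponding valuation.
Then $A(\wt)$ is the weight of $\Om$. We say that $u$ is \emph{bigraded} if its value on any element is the minimum
of its values on the bihomogeneous components. In this case $u + M\wt$, defined by adding
values on bihomogeneous elements, is a valuation for every $M \in \R$.
If $u$ is quasi-monomial, then so is $u + M\wt$, and
\[
A(u + M\wt) = A(u) + M A(\wt), \qquad b(u + M\wt) = b(u) + M\, b(\wt).
\]
\end{example}

\begin{lemma}
\label{l:lower}
Let $u \ge 0$ be a valuation on $B$ of finite log discrepancy.
\begin{enumerate}
\item
We have $u(g) \le d\, b(u)$ for every nonzero $g \in B_d$.
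\item
If $u = \ord_\La$ for a homogeneous prime divisor $\La \subset Y$, and two linearly independent
elements of $B_1$ vanish on $\La$, then $b(u) > 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subspaces $g^jB_{l-jd} \subset B_l$ give $W_l(u) \ge u(g)\sum_{j \ge 1} \dim B_{l-jd}$, and (1) follows.

For (2), let $P \subset \R^{N-1}$ be the Okounkov body of $B$ with respect to a flag in $\Proj B$
that starts with the image of $\La$ (see \cite{KK12}). Then $u$ induces an affine function $G \ge 0$ on $P$, and
\[
b(u) = \frac{N}{\vol P}\int_0^\infty \vol\{G \ge t\}\,dt.
\]
The pencil spanned by the two elements gives two distinct points of $P$ where $G \ge 1$. If $S$ is the
segment joining them, then $\{G \ge t\}$ contains $(1-t)P + tS$ for $0 < t < 1$.
The volume of this set is strictly larger than $(1-t)^{N-1}\vol P$, so $b(u) > 1$.
\end{proof}

\subsection{Translating valuations}

The next lemma is our source of test valuations.

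\begin{lemma}
\label{l:translate}
Let $u$ be a quasi-monomial valuation on $B$, let $\eta \ne 0$ be a derivation of $B$ of degree $-1$,
and let $\gamma > 0$. Set $j = u(\eta)$ and
\[
u'(g) := \min_{a \ge 0} \big( u(\eta^a g) - a(j+\gamma) \big) \qquad \text{for $g \in B$}.
\]
Then $u'$ is a quasi-monomial valuation on $B$. It agrees with $u$ on the kernel of $\eta$ in $K$,
it satisfies $u' \ge u - \gamma\deg$, and
\[
A(u') = A(u) - \gamma, \qquad b(u') \ge b(u) - \gamma.
\]
If a derivation $\xi$ of $B$ commutes with $\eta$ and $u(\xi) \ge 0$, then $u'(\xi) \ge 0$.
\end{lemma}

\begin{proof}
Since $\eta$ has negative degree, it is locally nilpotent. Extend $u$ monomially to $B[t]$, giving $t$ the
value $-(j+\gamma)$. Then $u'$ is the pullback of this extension along $\exp(t\eta) \colon B \to B[t]$.
All assertions except those on $A$ and $b$ follow at once.

We have $u'(\eta g) \ge u'(g) + j + \gamma$ for $g \in B$, with equality if the minimum defining $u'(g)$
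is attained at some $a \ge 1$. This happens when $u(\eta g) - u(g) < j+\gamma$. Hence $u'(\eta) = j + \gamma$.

The kernel $K^\eta \subset K$ has transcendence degree $N-1$. Choose coordinates $g_1,\dots,g_{N-1}$
for the restriction of $u$ to $K^\eta$. There is $\phi \in K$ such that
\[
\frac{dg_1}{g_1} \wedge\dots\wedge \frac{dg_{N-1}}{g_{N-1}} \wedge dg = \phi\, \eta(g)\, \Om
\qquad \text{for all $g \in K$}.
\]
The flow of $\eta$ preserves $\Om$, because the units of $B$ are constant and the additive group has no nontrivial characters.
Thus $\phi \in K^\eta$. We can complete $g_1,\dots,g_{N-1}$ to coordinates for $u$, and also to coordinates for $u'$.
By \eqref{eq:A} and \eqref{eq:order}, we get $A(u) = -u(\phi) - u(\eta)$ and $A(u') = -u(\phi) - u'(\eta)$.
Therefore $A(u') = A(u) - \gamma$.

If one filtration of a finite dimensional vector space dominates another, then the difference of their
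total weights on a subspace is at most the difference on the whole space, since the difference on the
quotient is nonnegative. We apply this to the embedding $g \mapsto (g,\eta g)$ of $B_l$ in $B_l \oplus B_{l-1}$,
noting that
\[
u(g) = \min\{u(g),\, u(\eta g) - j\}, \qquad u'(g) = \min\{u(g),\, u'(\eta g) - j - \gamma\}.
\]
Writing $D_l = W_l(u) - W_l(u')$, we obtain $D_l \le D_{l-1} + \gamma \dim B_{l-1}$.
Hence $D_l \le \gamma\sum_{i < l} \dim B_i$, which is asymptotic to $\gamma\, l \dim B_l/N$.
This proves that $b(u') \ge b(u) - \gamma$.
\end{proof}

\subsection{Minimizers}

Let $X$ be a log terminal Fano variety, and let $L$ be a Weil divisor with $-K_X \sim rL$
for an integer $r \ge 1$ and with $H^0(X,L) \ne 0$. The section ring $R = \bigoplus H^0(X,lL)$ defines a cone
of dimension $m = \dim X + 1$. A valuation $v \ge 0$ on $R$ is the sum of a valuation $\bar v$ on $X$, evaluated
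on sections, and of $\la\deg$ for some $\la \ge 0$. One has
\[
A(v) = A_X(\bar v) + \la r, \qquad b(v) = m\big(S_L(\bar v) + \la\big),
\]
where $S_L$ is the expected order of vanishing. Recall that the stability threshold is
$\delta(X) = \inf A_X(\bar v)/(rS_L(\bar v))$, and that $X$ is K-stable if $\delta(X) > 1$ (see \cite{BJ20}). Therefore
\[
\mu(R) := \inf_{v} \frac{A(v)}{b(v)} = \frac rm \min\{\delta(X),1\},
\]
where $v$ runs over the nontrivial valuations $v \ge 0$ on $R$. We call $v$ a \emph{minimizer} if it attains the infimum.

We use the following results of \cite{BJ20,LXZ22,BLZ22}, stated here for cones.

\begin{theorem}[Optimal Degeneration]
\label{t:LXZ}
Assume that $\delta(X) \le 1$.
\begin{enumerate}
\item
There is a minimizer which is not a multiple of $\deg$.
\item
Every minimizer $v$ is quasi-monomial, and $\gr_v R$ is finitely generated.
This ring is the section ring of a pair $(X_0,L_0)$ as above, and its canonical sheaf is generated by the initial form of $\Om$.
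Moreover $\delta(X_0) = \delta(X)$, so that $\mu(\gr_v R) = \mu(R)$.
\end{enumerate}
\end{theorem}

Existence is \cite[Theorem~E]{BJ20}. That a valuation computing $\delta(X) \le 1$ is quasi-monomial with finitely
generated graded ring, and that $X_0$ is a log terminal Fano variety, is in \cite{LXZ22}.
The valuations close to $v$ in its minimal rational simplex have the same graded ring and are again minimizers.
Thus $X_0$ is the central fiber of the special test configuration $\mathcal X$ induced by a divisorial minimizer,
and $\delta(X_0) = \delta(X)$ by \cite[Theorem~1.1]{BLZ22}.
The assertions on $L_0$ and $\Om$ follow by taking the relative cone over $\mathcal X$ with respect to the closure
of $L$, and applying adjunction.

\begin{lemma}
\label{l:compose}
Let $v$ be a minimizer as in Theorem~\ref{t:LXZ}, and let $w$ be a bigraded quasi-monomial valuation on $\gr_v R$
such that $Q = \gr_w\gr_v R$ is finitely generated. For all small $\ep > 0$ there are a valuation $v_\ep$ on $R$ and
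a homogeneous basis of $R$, compatible with both $v$ and $v_\ep$, whose initial forms are compatible with $w$, such that
\[
v_\ep(g) = v(g) + \ep\, w(\ini_v g)
\]
for all $g$ in the basis. Furthermore, $A(v_\ep) = A(v) + \ep A(w)$ and $b(v_\ep) = b(v) + \ep\, b(w)$.
\end{lemma}

\begin{proof}
Lift homogeneous generators of $Q$ to homogeneous elements $z_i \in R$. A basis of $Q$ consisting of monomials
lifts to a basis of $R$ consisting of monomials in the $z_i$. Each of the finitely many defining relations of $Q$
lifts to a relation among the $z_i$ in which the additional monomials have lexicographically larger weight $(v,w)$.
For small $\ep$, they have larger weight $v + \ep w$. The filtration of $R$ induced by the weights $v + \ep w$
therefore has a quotient of $Q$ as its graded ring. Comparing Hilbert functions, this ring is $Q$.
As $Q$ is a domain, the filtration is given by a valuation $v_\ep$, and the monomial basis has the stated properties.
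The formula for $b$ follows.

For $A$, choose among the $z_i$ elements whose images form a transcendence basis of $Q$. They are coordinates for $v$
and for $v_\ep$, and their initial forms are coordinates for $w$. If $h$ is the corresponding coefficient
in \eqref{eq:A}, then $v_\ep(h) = v(h) + \ep\, w(\ini_v h)$ for small $\ep$.
\end{proof}

\section{Degenerations of the ambient space}
\label{s:ambient}

Let $X$ be as in Theorem~\ref{t:main}. We set $m = n+1$ and $N = m + c$, and write
\[
R = S/(f_1,\dots,f_c), \qquad S = \C[x_1,\dots,x_N], \qquad \deg f_i = d_i,
\]
for the homogeneous coordinate ring of $X$. It is the section ring of $\O_X(1)$.

\emph{Throughout this section we assume that $\delta(X) \le 1$.} Let
\[
\mu = \mu(R), \qquad \kappa = \sum \Big(1-\frac 1{d_i}\Big), \qquad a_i = 1 - \frac{\mu}{d_i}.
\]
We have $0 < \mu \le r/m$ and $m - r = \kappa\bar d$. The hypothesis $r < \bar d$ gives the first of the following relations,
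and the second is immediate:
\begin{equation}
\label{eq:mu}
\mu\kappa < 1-\mu, \qquad \sum a_i = c(1-\mu) + \mu\kappa.
\end{equation}

For a valuation $v$ on $R$, we denote by $\la_1(v) \le \dots \le \la_N(v)$ its values on a compatible basis of $R_1$.
We fix a minimizer $v$ with $\la_1(v) = 0$, and write $\la_i = \la_i(v)$ and $\bar R = \gr_v R$.
Let $Z \subset X$ be the center of $v$.

We attach to the equations $f_i$ some numbers $o_i$. If $Z$ is not a singular point of $X$, then we set $o_i = 0$ for all $i$.
If $Z$ is a singular point $p$, then the Jacobian matrix of the $f_i$ has rank $c-1$ at $p$.
After adding to one equation multiples of equations of no larger degree, and renumbering, we can assume that
$df_1$ vanishes at $p$. In this case we set $o_1 = \la_2 = v(\fm_p)$, and $o_i = 0$ for $i \ge 2$.

The $c \times c$ minors of the Jacobian matrix generate the unit ideal at a smooth point of $X$,
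and the maximal ideal at an ordinary double point. In both cases, therefore,
\begin{equation}
\label{eq:minor}
\min\{ v(\Delta) \mid \text{$\Delta$ is a $c \times c$ Jacobian minor} \} = \sum o_i.
\end{equation}

\begin{lemma}
\label{l:Mather}
We have $A(v) \ge (n-1)\la_3$.
\end{lemma}

\begin{proof}
This is a bound on the Mather log discrepancy. Take the $x_i$ to be a compatible basis of $R_1$, and
let $\Delta$ be a minor attaining the minimum in \eqref{eq:minor}.
The wedge of the differentials of the $m$ complementary variables is $\pm\Delta\,\Om$.
Hence $A(v) \ge \la_1 + \dots + \la_m - v(\Delta) \ge \la_3 + \dots + \la_m$.
\end{proof}

\subsection{Extending the valuation}

Choose homogeneous elements $y_1,\dots,y_M \in R$ whose initial forms generate $\bar R$, and give $y_k$ the weight $v(y_k)$.
Every $g \in R$ is then a polynomial in the $y_k$ all of whose monomials have weight at least $v(g)$.
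Let $\phi_j$ be finitely many bihomogeneous generators of the ideal of relations of $\bar R$. Each $\phi_j$ is the part of lowest
weight of a homogeneous relation $\psi_j$ among the $y_k$.

If $\tilde y_k \in S$ are homogeneous lifts of the $y_k$, then the $\tilde y_k$ and the $f_i$ generate $S$, and we can write
\begin{equation}
\label{eq:chi}
\psi_j(\tilde y) = \chi_j(\tilde y, f),
\end{equation}
where $\chi_j$ is homogeneous and each of its monomials involves some $f_i$.
Given $s \in \R$, we give $f_i$ the weight $s + o_i$. We say that $s$ is \emph{admissible} if the lifts and the $\chi_j$ can be chosen so that,
for every $j$, all monomials of $\chi_j$ have weight at least the weight of $\phi_j$.

All large $s$ are admissible. Only finitely many monomials can occur in the $\chi_j$, whatever the choices.
It follows that the set of admissible numbers is either $\R$ or a closed half-line $[s_0,\infty)$.

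Fix an admissible $s > 0$ together with corresponding lifts. The weights of the $\tilde y_k$ and $f_i$ induce a filtration of $S$.
Let $B$ be its graded ring, and let $t_i \in B$ be the class of $f_i$ in weight $s+o_i$.
The ring $B$ is graded by degree and by weight. We write $B^\la$ for the part of weight $\la$; it vanishes for $\la < 0$.

\begin{lemma}
\label{l:B}
The elements $t_1,\dots,t_c$ form a regular sequence, $B/(t_1,\dots,t_c) = \bar R$, and $Y = \Spec B$ is a cone.
The filtration is given by a valuation $\tilde v \ge 0$ on $S$. We have $\tilde v(g) \le v(g|_X)$ for $g \in S$,
with equality for linear forms.
\end{lemma}

\begin{proof}
The filtration of $S$ maps onto that of $R$. This gives a surjection $B/(t_1,\dots,t_c) \to \bar R$, which is an isomorphism
because the relations $\phi_j$ hold in the source by \eqref{eq:chi}.
The Hilbert series of $B$ and $\bar R$ are those of $S$ and $R$, so they differ by the factor $\prod(1-q^{d_i})$.
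Hence the $t_i$ form a regular sequence.

By Theorem~\ref{t:LXZ}, $\bar R$ is Gorenstein with rational singularities.
The same holds for $B$ at the vertex by \cite{Elk78}, and thus everywhere, using the grading.
In particular $B$ is a normal domain and $Y$ is a cone. The remaining assertions follow.
\end{proof}

We normalize the form $\Om_Y$ on $Y$ so that its residue along $t_1 = \dots = t_c = 0$ is the initial form $\bar\Om$ of $\Om$.

\begin{proposition}
\label{p:adjunction}
If $u$ is a bigraded quasi-monomial valuation on $B$ which is nonnegative on $B^0$, then
\[
\Phi(u) := A(u) - \sum a_i\, u(t_i) - \mu\, b(u) \ge 0.
\]
\end{proposition}

\begin{proof}
The weight grading has $A(\wt) = A(v) + \sum (s+o_i)$ and $b(\wt) = b(v) + \sum (s+o_i)/d_i$.
Since $1-a_i = \mu/d_i$ and $v$ is a minimizer, we get $\Phi(\wt) = 0$.
By Example~\ref{eg:twist} we can add a large multiple of $\wt$ to $u$. We may thus assume that $u$ is nontrivial and $u \ge 0$.

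Let $\fa_k = \{g \in B \mid u(g) \ge k\}$ and $D = \sum a_i\{t_i = 0\}$.
We degenerate $B$ by the $t_1$-adic filtration, then by the $t_2$-adic filtration, and so on.
The pair $(Y,D)$ degenerates to the log terminal pair $(Y',D')$, where
$Y' = \Spec \bar R[t_1,\dots,t_c]$ and $D' = \sum a_i\{t_i = 0\}$.
The ideals $\fa_k$ degenerate to a graded sequence of ideals $\fb_k$ with the same Hilbert functions.
These are invariant under the torus generated by the degree grading and the rescalings of the $t_i$.
Log canonical thresholds are lower semicontinuous, and for homogeneous data they are computed at the vertex. Hence
\[
\lct(Y',D';\fb_\bullet) \le \lct(Y,D;\fa_\bullet) \le A(u) - \sum a_i\,u(t_i).
\]

The threshold on the left is the infimum of the log discrepancies $A_{Y',D'}(u')$, where $u' \ge 0$
runs over the quasi-monomial valuations with $u'(\fb_k) \ge k$ for all $k$ (see \cite{JM12,BJ20}).
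By equivariant resolution of the asymptotic multiplier ideals, it suffices to take $u'$ invariant under the torus.
Such a $u'$ is the monomial extension of a valuation $w \ge 0$ on $\bar R$, with values $\sigma_i \ge 0$ on the $t_i$.
It satisfies $b(u') \ge b(u)$, by the equality of Hilbert functions.
Using $\mu(\bar R) = \mu$ and Example~\ref{eg:product}, we conclude that
\[
A_{Y',D'}(u') = A(w) + \sum (1-a_i)\sigma_i \ge \mu\Big(b(w) + \sum \frac{\sigma_i}{d_i}\Big) = \mu\, b(u') \ge \mu\, b(u).
\qedhere
\]
\end{proof}

\subsection{Limits of constant vector fields}

Let $V$ be the space of constant vector fields on $\A^N = \Spec S$. Let $\tau$ be the smallest number such that
$\tilde v(\partial g) \ge \tilde v(g) - \tau$ for all $\partial \in V$ and $g \in S$. It is enough to test this on the generators,
and testing it on linear forms shows that $\tau \ge \la_N > 0$.

Each $\partial \in V$ induces a derivation $\xi_\partial$ of $B$, of degree $-1$ and weight $-\tau$.
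These derivations commute and are not all zero. Let $\Xi$ be the vector space they form, and let
$\rho \ge 1$ be its rank over the function field $K$ of $Y$.
The space $\Xi$ induces all linear functionals on $B_1^\tau$, so that
\begin{equation}
\label{eq:rho}
\dim B_1^\tau \le \rho.
\end{equation}

\begin{proposition}
\label{p:rank}
We have $\tau = s$, $\rho = c$, and $s > \la_m$. The matrix $(\xi t_i)$, where $\xi$ runs over a basis of $\Xi$,
has a $c \times c$ minor $\Delta$ whose image in $\bar R$ is nonzero.
\end{proposition}

\begin{proof}
We have $\tilde v(\partial f_i) \ge o_i$ for all $\partial \in V$. This is clear if $o_i = 0$, and otherwise it holds because
$\partial f_1$ lies in the ideal of $p$. We also have $\tilde v(\partial f_i) \ge s + o_i - \tau$.
By \eqref{eq:minor} it follows that $\tau \ge s$, and that the last assertion holds if $\tau = s$.

Choose $\xi_1,\dots,\xi_\rho \in \Xi$ independent over $K$. Starting from the trivial valuation, we apply
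Lemma~\ref{l:translate} with $\gamma = 1$ to each of them in turn. At the $k$-th step $\xi_k$ has order zero.
Indeed, its order is nonnegative by the lemma, and it acts nontrivially on the common kernel of $\xi_1,\dots,\xi_{k-1}$ in $K$,
where the current valuation is trivial. We obtain a bigraded valuation $u$, vanishing on $B^0 \setminus\{0\}$, with
\[
u(g) = -\max\{\, |\alpha| \mid \xi^\alpha g \ne 0 \,\}, \qquad A(u) = -\rho, \qquad b(u) \ge -\rho.
\]
Setting $k_i = -u(t_i)$, Proposition~\ref{p:adjunction} gives
\begin{equation}
\label{eq:rank}
(1-\mu)\rho \le \sum a_i k_i.
\end{equation}

If $\tau > s$, then all $\xi t_i$ vanish, as $\tilde v(\partial f_i) \ge o_i > s + o_i - \tau$. This contradicts \eqref{eq:rank}.
Hence $s = \tau \ge \la_N$, and $\rho \ge c$. Since $B$ has no elements of negative weight, we have $k_i \le 1 + o_i/s$.

Suppose that some $k_i$ is at least $2$. Then $Z$ is a singular point, $\la_2 = \dots = \la_N = s$, $k_1 = 2$, and $k_i \le 1$ for $i \ge 2$.
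By \eqref{eq:rho}, $\rho \ge N-1 = n+c$. Note that $a_1 \le (1-\mu) + \mu\kappa$. From \eqref{eq:rank} and \eqref{eq:mu} we get
\[
(1-\mu)\,n \le \mu\kappa + a_1 < 3(1-\mu),
\]
which is impossible because $n \ge 3$.

Therefore $k_i \le 1$ for all $i$, and $(1-\mu)(\rho - c) \le \mu\kappa < 1-\mu$. This shows that $\rho = c$.
By \eqref{eq:rho}, at most $c$ of the numbers $\la_i$ are equal to $s$, so $\la_m < s$.
\end{proof}

In particular, every positive admissible number is at least $\la_N$. The admissible numbers thus have a minimum $s_0 > 0$.
\emph{From now on we take $s = s_0$.}

By Proposition~\ref{p:rank}, the $K$-span of $\Xi$ has a basis $\theta_1,\dots,\theta_c$ with $\theta_i t_j = \delta_{ij}$, and
\begin{equation}
\label{eq:xi}
\xi = \sum (\xi t_i)\,\theta_i \qquad \text{for all $\xi \in \Xi$}.
\end{equation}
Every element of weight less than $s$ is killed by $\Xi$. This applies to the coefficients $\xi t_i$, which have weight $o_i \le \la_2 < s$.
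Hence the $\theta_i$ are commuting locally nilpotent derivations of $B[1/\Delta]$. If $E$ is their common kernel, then
\begin{equation}
\label{eq:product}
B[1/\Delta] = E[t_1,\dots,t_c], \qquad E \cong \bar R[1/\Delta], \qquad \theta_i = \partial/\partial t_i.
\end{equation}
Let $F \subset K$ be the fraction field of $E$, which we identify with that of $\bar R$. Since the units of $E[t_1,\dots,t_c]$ lie in $E$, we have
\begin{equation}
\label{eq:Omega}
\Om_Y = \bar\Om \wedge dt_1 \wedge\dots\wedge dt_c.
\end{equation}

\begin{lemma}
\label{l:pole}
Some $\theta_i$ has a pole along a prime divisor of $Y$.
\end{lemma}

\begin{proof}
Otherwise the $\theta_i$ preserve $B$, by normality. Then $B = B'[t_1,\dots,t_c]$, where their common kernel $B'$
is a bigraded subalgebra mapping isomorphically onto $\bar R$.
By adding elements of the ideal $(f_1,\dots,f_c)$, we can modify the lifts $\tilde y_k$ so that their initial forms lie in $B'$
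and have the same images in $\bar R$ as before. Then $\tilde v(\psi_j(\tilde y))$ is strictly larger than the weight of $\phi_j$.

Let $y^\beta$ run over monomials giving a basis of $\bar R$. The products $\tilde y^\beta f^\alpha$ form a basis of $S$ compatible with $\tilde v$.
In the expansion of $\psi_j(\tilde y)$ in this basis there are no terms with $\alpha = 0$, because $\psi_j(y) = 0$ in $R$.
We obtain relations \eqref{eq:chi} in which all monomials of $\chi_j$ have weight strictly larger than the weight of $\phi_j$.
Thus some number smaller than $s_0$ is admissible, a contradiction.
\end{proof}

\section{K-stability}

We keep the notation and the assumption $\delta(X) \le 1$ of Section~\ref{s:ambient}.
The pole found in Lemma~\ref{l:pole} gives a direction in which the minimizer can be moved.

\begin{proposition}
\label{p:direction}
There is a bigraded quasi-monomial valuation $w$ on $\bar R$ with the following properties.
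\begin{enumerate}
\item
We have $A(w) = 0$, $b(w) \ge 0$, and $w \ge -\deg$.
\item
There is a linear form $x_* \in \bar R_1$, of weight less than $\la_3$, with $w(x_*) = 1$.
Every linear form of weight less than $s$ which is not proportional to $x_*$ has value zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\La$ be any prime divisor along which some $\theta_i$ has a pole. It is a component of $\{\Delta = 0\}$, so it is bihomogeneous and
invariant under the flows of $\Xi$. We say that a bigraded quasi-monomial valuation $u$ on $B$ is \emph{attached to $\La$} if
\[
u|_F = \ord_\La|_F, \qquad u(t_i) \ge 0 \text{ for all $i$}, \qquad u(\xi) \ge 0 \text{ for all $\xi \in \Xi$}.
\]
For instance, $\ord_\La$ is attached to $\La$. Since $B^0 \subset F$, Proposition~\ref{p:adjunction} gives
\begin{equation}
\label{eq:attached}
A(u) \ge \mu\, b(u) \qquad \text{for every $u$ attached to $\La$}.
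\end{equation}

We say that such a $u$ \emph{can be lowered} if there is a bihomogeneous derivation $\eta$ of $B$ of degree $-1$,
in the $F$-span of the $\theta_i$, such that
\[
\gamma := \min_i u(\eta t_i) - u(\eta) > 0.
\]
In this case we apply Lemma~\ref{l:translate} with this $\eta$ and $\gamma$. Since $\eta$ commutes with $\Xi$ and $\eta^2t_i = 0$,
the resulting valuation $u'$ is again attached to $\La$. It satisfies
\begin{equation}
\label{eq:lowering}
A(u') - \mu\, b(u') \le A(u) - \mu\, b(u) - (1-\mu)\gamma.
\end{equation}

Suppose that $\ord_\La$ can be lowered and that a nonzero linear form vanishes on $\La$.
Then $\gamma$ is a positive integer, $A(\ord_\La) = 1$, and $b(\ord_\La) \ge 1$ by Lemma~\ref{l:lower}.
Comparing \eqref{eq:attached} and \eqref{eq:lowering}, we see that $\gamma = 1$ and $b(\ord_\La) = 1$.
By Lemmas~\ref{l:lower} and~\ref{l:translate}, we arrive at the following conclusion.
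\begin{itemize}
\item[$(*)$]
The linear forms vanishing on $\La$ are the multiples of a single form $x_*$, and $\ord_\La(x_*) = 1$.
There is a valuation $u \ge -\deg$ attached to $\La$ with $A(u) = 0$ and $b(u) \ge 0$.
\end{itemize}
Note that the valuation $u$ in $(*)$ cannot be lowered, again by \eqref{eq:attached} and \eqref{eq:lowering}.

We claim that $\La$ can be chosen so that $(*)$ holds, the weight of $x_*$ is less than $\la_3$, and $u(\theta_i) \ge 0$ for all $i$.
We will use the following observation: if $h\theta_i$ is a nonzero bihomogeneous derivation of $B$ of degree $-1$, with $h \in F$,
then every attached valuation for which $\theta_i$ has negative order can be lowered. There are three cases.

\smallskip
\emph{Case 1: $Z$ is a singular point $p$.}
The space $B_1^0$ is spanned by a single form $x$. Let $U = B_1^{\la_2}$. The square of the ideal of $p$ has value at least $2\la_2$, so every
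$\xi \in \Xi$ has the form
\[
\xi = x^{d_1-2}\ell\,\theta_1 + \sum_{i \ge 2} e_i\, x^{d_i-1}\theta_i, \qquad \ell \in U, \quad e_i \in \C.
\]
The Jacobian minors generate $\fm_p \subset \O_{X,p}$. Hence the maximal minors of $(\xi t_i)$ span $U$ times a power of $x$.
This means that the map $\Xi \to U \oplus \C^{c-1}$ sending $\xi$ to $(\ell,e_2,\dots,e_c)$ is surjective.
Thus $\Xi$ contains $x^{d_1-2}\ell\,\theta_1$ for every $\ell \in U$, and $x^{d_i-1}\theta_i$ for every $i \ge 2$.

Let $\La$ be given by Lemma~\ref{l:pole}. Either $x$ vanishes on $\La$, or all of $U$ does. By the observation, $\ord_\La$ can be lowered, so $(*)$ holds.
By the observation again, $u(\theta_i) \ge 0$ for all $i$.
Finally, either $x_* = x$ or $U$ is spanned by $x_*$, and in both cases $x_*$ has weight less than $\la_3$.

\smallskip
In the two remaining cases $Z$ is not a singular point. Then $B^0$ is the homogeneous coordinate ring of $Z$,
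and $(\xi_\partial t_i)$ is the restriction to $Z$ of the Jacobian matrix $(\partial f_i)$.

\smallskip
\emph{Case 2: $x^{d_i-1}\theta_i$ preserves $B$ for all $i$ and all $x \in B_1^0$.}
Let $\La$ be given by Lemma~\ref{l:pole}. All of $B_1^0$ vanishes on $\La$. As before, the observation shows that $(*)$ holds and that
$u(\theta_i) \ge 0$ for all $i$. Moreover $B_1^0$ is spanned by $x_*$, which therefore has weight $0 < \la_3$.

\smallskip
\emph{Case 3: some $x^{d_i-1}\theta_i$, with $x \in B_1^0$, has a pole along a prime divisor $\La$.}
We can assume that $x$ has minimal order along $\La$ among the elements of $B_1^0$. Set $\theta_i' = x^{d_i-1}\theta_i$.
By \eqref{eq:xi}, the coefficients of $\xi_\partial$ in the basis $\theta_i'$ are the functions $\partial f_i/x^{d_i-1}$ on $Z$.
They are regular at the center of $\ord_\La$ on $Z$. If their matrix had rank $c$ there, then the $\theta_i'$ would be regular along $\La$.
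So this center is a singular point $p$ of $X$. As $Z \ne \{p\}$, some nonzero element of $B_1^0$ vanishes at $p$, and every such element vanishes on $\La$.

Let $V_p \subset V$ be the kernel of the Jacobian matrix at $p$, and let $\partial_2,\dots,\partial_c$ span a complement.
Let $a = \ord_\La(\fm_p) > 0$, and pick $h \in \fm_p \subset \O_{Z,p}$ of order $a$.
The Jacobian minors generate $\fm_p$, and those involving two columns from $V_p$ have order at least $2a$.
Hence there is $\partial_1 \in V_p$ such that the minor with columns $\partial_1,\dots,\partial_c$ has order exactly $a$.
The matrix expressing
\[
h^{-1}\xi_{\partial_1},\ \xi_{\partial_2},\ \dots,\ \xi_{\partial_c}
\]
in the basis $\theta_i'$ is therefore invertible over the valuation ring of $\ord_\La|_F$.

Now let $u''$ be attached to $\La$, with $u''(\theta_i') < 0$ for some $i$. The derivations $\xi_{\partial_2},\dots,\xi_{\partial_c}$ have nonnegative order, so
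$h^{-1}\xi_{\partial_1}$ has negative order. Thus
\[
u''(\xi_{\partial_1}) < a \le \min_j u''(\xi_{\partial_1}t_j),
\]
and $u''$ can be lowered. This applies to $\ord_\La$, so $(*)$ holds.
It follows that $B_1^0$ is spanned by $x$ and $x_*$, and that $\ord_\La(x) = 0$. In particular $x_*$ has weight $0 < \la_3$.
Since $u$ cannot be lowered, we get $u(\theta_i) = u(\theta_i') \ge 0$ for all $i$. This proves the claim.

\smallskip
We let $w = \ord_\La|_F$, viewed as a valuation on $\bar R$ through \eqref{eq:product}.
The linear forms of weight less than $s$ belong to $E$, so (2) follows from the claim.

For $g = \sum g_\alpha t^\alpha$ with $g_\alpha \in F$, Taylor's formula reads
\[
g_\alpha = \sum_\beta \frac{(-t)^\beta\,\theta^{\alpha+\beta}g}{\alpha!\,\beta!}.
\]
Since $u(t_i) \ge 0$ and $u(\theta_i) \ge 0$, this shows that $u(g) = \min w(g_\alpha)$. In other words, $u$ is the monomial extension of $w$
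with $u(t_i) = 0$. By \eqref{eq:Omega}, we have $A(w) = A(u) = 0$.

The ring $B$ is free over $\C[t_1,\dots,t_c]$ on homogeneous lifts of a basis of $\bar R$.
Hence the lexicographically first term $g_\alpha t^\alpha$ of a nonzero $g \in B$ lies in $\bar R[t_1,\dots,t_c]$, and $w(g_\alpha) \ge u(g)$.
Passing to first terms preserves the dimension of subspaces of $B_l$. By Example~\ref{eg:product}, we get $b(w) \ge b(u) \ge 0$.
Taking $\alpha = 0$, we also get $w \ge -\deg$. This proves (1).
\end{proof}

\begin{proposition}
\label{p:move}
Let $v$ be any minimizer on $R$ which is not a multiple of $\deg$. For all small $\ep > 0$ there is a minimizer $v_\ep$ such that
$|v_\ep(g) - v(g)| \le m\ep\, l$ for all nonzero $g \in R_l$, and
\[
A(v_\ep) = A(v), \qquad \la_3(v_\ep) = \la_3(v), \qquad \la_1(v_\ep) + \la_2(v_\ep) = \la_1(v) + \la_2(v) + \ep.
\]
\end{proposition}

\begin{proof}
Since $\mu m \le r$, the valuation $v - \la_1(v)\deg$ is also a minimizer. We will move it without changing $A$ or $b$,
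and can then add back $\la_1(v)\deg$. We may therefore assume that $\la_1(v) = 0$.

Let $w$ be given by Proposition~\ref{p:direction}. It is nonnegative on the part of $\bar R$ of weight zero, which is generated by linear forms.
Hence $w + M\wt \ge 0$ for large $M$. As $\mu(\bar R) = \mu$, $A(w) = 0$ and $b(w) \ge 0$, we conclude that $b(w) = 0$ and that
$w + M\wt$ is a minimizer on $\bar R$. By Theorem~\ref{t:LXZ}, the ring $\gr_w \bar R$ is finitely generated.
Applying Lemma~\ref{l:lower} to $w + \deg \ge 0$, which has $b(w+\deg) = m$, we find that $|w| \le m\deg$ on homogeneous elements.

Let $v_\ep$ be given by Lemma~\ref{l:compose}. It has the same invariants $A$ and $b$ as $v$, and it satisfies the stated bound.
Among the numbers $\la_i$ which are less than $s$, the one corresponding to $x_*$ increases by $\ep$, and the others do not change.
Those equal to $s$ remain larger than $\la_m$ for small $\ep$. Since the weight of $x_*$ is less than $\la_3$, and $\la_3 \le \la_m < s$,
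we obtain the assertions on the $\la_i$. In particular $v_\ep \ge 0$, so $v_\ep$ is a minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that $r \ge n-1$. Then $\sum(d_i-1) \le 2$, and the conditions $n \ge 3$ and $r < \bar d$ force $X$ to be a cubic threefold.
A cubic threefold with at most ordinary double points is GIT stable \cite{All03}, hence K-stable by \cite{LX19}.

We can thus assume that $r \le n-2$. Suppose, for a contradiction, that $\delta(X) \le 1$.
By Theorem~\ref{t:LXZ}, there is a minimizer $v_0$ with $\la_1(v_0) = 0$.
Since $A(v_0) > 0$, Lemma~\ref{l:Mather} implies that
\[
A(v_0) > r\la_3(v_0).
\]
Let $\cM$ be the set of minimizers $v$ with $A(v) = A(v_0)$ and $\la_3(v) = \la_3(v_0)$.
Multiples of $\deg$ satisfy $A = r\la_3$, so none of them lies in $\cM$. We give $\cM$ the distance
\[
d(v,v') = \sup\big\{\, |v(g) - v'(g)|/l \ \big|\ l \ge 1,\ 0 \ne g \in R_l \,\big\},
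\]
which is finite by Lemma~\ref{l:lower}.

This metric space is complete. Indeed, a Cauchy sequence converges to a valuation $v \ge 0$ on $R$.
The functions $b$ and $\la_i$ are Lipschitz for $d$, and $A$ is lower semicontinuous. Hence
$A(v) \le A(v_0) = \mu\, b(v_0) = \mu\, b(v)$, and equality holds by the definition of $\mu$. Thus $v \in \cM$.

The function $\varphi = \la_1 + \la_2$ is continuous on $\cM$ and bounded above by $2\la_3(v_0)$.
By Ekeland's variational principle \cite{Eke74}, there is $v \in \cM$ such that
\[
\varphi(v') \le \varphi(v) + \frac 1{2m}\, d(v,v') \qquad \text{for all $v' \in \cM$}.
\]
On the other hand, Proposition~\ref{p:move} gives $v_\ep \in \cM$ with $\varphi(v_\ep) = \varphi(v) + \ep$ and $d(v,v_\ep) \le m\ep$.
This is a contradiction.

Therefore $\delta(X) > 1$, and $X$ is K-stable. In either case, the existence of a weak K\"ahler--Einstein metric follows from
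the Yau--Tian--Donaldson correspondence for log terminal Fano varieties \cite{LXZ22}.
\end{proof}

\begin{example}
\label{eg:sharp}
The quartic del Pezzo surface $x_0x_1 = x_2x_3 = x_4^2$ in $\P^4$ has index one and four ordinary double points.
For general quadratic forms $q,q'$ in $x_2,\dots,x_5$, the threefold $x_0x_1 + q = q' = 0$ in $\P^5$ has two ordinary double points
and satisfies $r = \bar d = 2$. Both varieties carry a nontrivial action of $\mathbb G_m$, so neither is K-stable.
Thus neither inequality in Theorem~\ref{t:main} can be relaxed without excluding some multidegrees.
\end{example}

\begin{remark}
The essential use of the hypothesis $r < \bar d$ is in Proposition~\ref{p:rank}, where it forces $\rho = c$.
For larger index the same computation, when all $k_i \le 1$, only gives $\rho - c \le r/\bar d$.
To go further by this method, one has to understand the limits of constant vector fields in the $\rho - c$ directions
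tangent to the fibers of $(t_1,\dots,t_c)$.
\end{remark}

\end{document}
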